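\documentclass[reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\tht}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\Om}{\Omega}
\newcommand{\bdy}{\partial}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\sJ}{\mathsf{J}}
\newcommand{\nrm}[1]{\lVert#1\rVert}

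\title[On blow-up of patches beyond the Osgood threshold]{On finite-time blow-up of patches in the whole plane for a family of active scalar equations beyond the Osgood threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study patch solutions of the active scalar equations obtained from the generalized surface quasi-geostrophic (gSQG) family by inserting a logarithmic multiplier in the constitutive law. At the Euler endpoint, smooth patches are known to stay smooth when the multiplier satisfies an Osgood condition. We prove that this condition is sharp in the whole plane: whenever it fails, there are two $C^\infty$ patches, a positive distance apart, that develop a singularity in finite time. There is no boundary and no force. For every $k$, the same argument gives finite-time singularities of $C^k$ patches for the gSQG equations with sufficiently small exponent. Earlier singular examples start from patches that touch a wall or each other. The proof rests on an \textit{auxiliary front}, which is solved backward in time and feels the defects of the true solution only at long range. It allows one to place a smooth interface on a stable manifold without any regularity estimate near the singular point.
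\end{abstract}

\maketitle

{\noindent\small\textbf{Keywords:} generalized SQG equation, loglog-Euler equation, patch solutions, Osgood condition, finite-time singularity, auxiliary front}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this article is the formation of singularities for the following family of active scalar equations on $\RR^2$:
\begin{align}\label{eq:main}
\bdy_t\tht+u\cdot\nabla\tht=0,\qquad u=\nabla^\perp\psi,\qquad \Delta\psi=\Lambda^\be p(D)\tht.
\end{align}
Here $\Lambda=(-\Delta)^{1/2}$, $\be\ge0$, and $p(D)$ is a radial, slowly varying multiplier. The choice $p\equiv1$ gives the generalized surface quasi-geostrophic (gSQG) equations, which include the 2D Euler equation ($\be=0$) and the SQG equation ($\be=1$).

Kumar and Martinez \cite{KM} developed a local theory in borderline Sobolev spaces for \eqref{eq:main} with an added logarithmic dissipation. Their global result \cite[Theorem 4.1]{KM} concerns $\be=0$ and
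\begin{align}\label{def:loglog}
p(D)=\big(\ln(I+\ln(I-\Delta))\big)^\gamma,
\end{align}
with $0\le\gamma\le1$. This is also the range in which Chae, Constantin and Wu \cite{CCW} had obtained global regularity without dissipation. The reason for the restriction is the Osgood condition
\begin{align}\label{cond:osgood}
\int_2^\infty\frac{dr}{r\,p(r)\ln r}=\infty,
\end{align}
under which global regularity was proved in \cite{Elgindi,DKSV}. It is natural to ask whether \eqref{cond:osgood} is a limit of the method or a true threshold.

We answer this question for \textit{patches}, that is, solutions which are constant on finitely many moving domains and zero elsewhere. For the Euler equation the boundary of a smooth patch stays smooth \cite{Chemin,BertozziConstantin}. Elgindi \cite{Elgindi} extended this to multipliers obeying \eqref{cond:osgood} and mild structural hypotheses; see Tan, Xue and Xue \cite{TXX} for higher regularity and for several patches. For the gSQG equations, patches are locally well-posed \cite{Gancedo,KYZ}. Numerical evidence of blow-up goes back to \cite{CFMR}, while splash singularities with bounded curvature are excluded \cite{GancedoStrain}.

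The rigorous examples of blow-up have relied on contact. Kiselev, Ryzhik, Yao and Zlato\v s \cite{KRYZ}, building on \cite{KS}, proved blow-up for small $\be>0$ in the half-plane, for patches attached to the boundary. The range of $\be$ was enlarged in \cite{GancedoPatel,Zlatos}. Miao, Tan, Xue and Xue \cite{MTXX} treated multipliers violating \eqref{cond:osgood} in the same geometry. Jeon and Zlato\v s \cite{JZ} obtained singularities in the plane for patches that touch each other initially. For separated patches, Denisov \cite{Denisov} showed that two Euler patches can merge at a double exponential rate and form a corner, with the help of a prescribed external strain. Recent work on related questions includes self-similar gSQG patches \cite{GSP}, blow-up for gSQG in the Sobolev well-posedness regime \cite{CDLM}, and double exponential growth for the Euler equation on the plane \cite{CZ}.

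Here we remove the contact. When $\be=0$ and \eqref{cond:osgood} fails, we find two $C^\infty$ patches with disjoint closures that become singular in finite time (Theorem \ref{thm:euler}). Thus \eqref{cond:osgood} is the exact threshold for the global regularity of smooth patches in $\RR^2$. When $\be>0$ is small, we obtain the same conclusion with boundaries of any prescribed finite smoothness (Theorem \ref{thm:gsqg}). To our knowledge, these are the first finite-time singularities of bounded, separated, regular patches in the whole plane for any equation of the form \eqref{eq:main}.

\subsection{The Auxiliary Front}
We take $\tht$ odd in $x$. Suppose that, near a point of the axis $\{x=0\}$, the right-hand patch fills the lower quadrant down to a scale $\de$. As in \cite{BahouriChemin,KS}, the flow at a distance $r\ge\de$ from that point is then close to a hyperbolic flow $2S(r)(-x,y)$. When $\be=0$, the rate $S(r)$ is roughly $p(1/r)\ln(1/r)$. The upper side of the patch is carried toward the axis, and it arrives in finite time if \eqref{cond:osgood} fails.

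In the half-plane constructions the incoming side is held in place by the wall. In our setting it is a free interface lying along the contracting direction, so every transversal error is amplified. It must be placed on the stable manifold of the flow, with an accuracy that becomes perfect at the blow-up time. That manifold depends on the whole future of the solution, including the rounded corner, where we have no regularity estimates. Yet the initial interface has to be smooth.

To get around this, we compare the true patch with the region below a graph $y=f(t,x)$, and call $\vt=\tht-\one_{\{y<f\}}$ the \textit{defect}. Let $e$ be the velocity induced by $\vt$ at very short range. We ask the graph to move with the velocity $u-e$:
\begin{align}\label{eq:front:intro}
\bdy_tf=(u-e)(x,f)\cdot(-\bdy_xf,1).
\end{align}
We call it the \textit{auxiliary front}. It has two useful properties.
\begin{enumerate}
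\item The defect enters \eqref{eq:front:intro} only through a smooth field. The equation can therefore be solved backward in time, which is the stable direction, with bounds on many derivatives.
\item The true interface is pushed away from the graph only by $e$. Since $e$ has short range, it cannot carry the defect upstream. This gives a forward estimate for $\vt$ with a very singular weight, and the estimate uses no regularity of $\tht$.
\end{enumerate}
The range of $e$ is tied to the size of the weight so that both properties hold at once. A fixed point argument joins them.

Several ingredients have precedents. Solving for unstable components backward in time is the Lyapunov--Perron method. Lemma \ref{lem:BS} is a crude form of the key lemma of \cite{KS}, and the cancellation in Proposition \ref{prop:linear} is the one used for contour equations in \cite{Gancedo}. Weighting a defect by its distance to an interface is familiar from the stability of circular patches \cite{SV} and from weak--strong uniqueness \cite{FH}. The symmetrization of the kernel is standard in confinement estimates \cite{ISG}.

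\section{Mathematical Preliminaries}

We write $z=(x,y)$, $z^\perp=(-y,x)$ and $\HH=\{x>0\}$. The reflection of a set $\Om$ across $\{x=0\}$ is denoted by $\widetilde\Om$, and \textit{odd} always means odd in $x$. We fix a smooth even function $\chi:\RR\to[0,1]$ that equals $1$ on $[-1,1]$ and vanishes outside $(-2,2)$. The following inequality follows by rearrangement:
\begin{align}\label{est:bathtub}
\Big(\int_\RR|a(s)|\,ds\Big)^2\le4\int_\RR|s||a(s)|\,ds\qquad\text{whenever }|a|\le1.
\end{align}

\subsection{Scale-invariant Sobolev norms}
Functions of $x>0$ will also be regarded as functions of $X=\ln x$. With $\varpi(X)=(1-|X|/3)_+$, set
\[
E_n(h;X_0)=\sum_{j=0}^n\int_\RR\varpi(X-X_0)|\bdy_X^jh|^2\,dX,\qquad \nrm{h}_n^2=\sup_{X_0\in\RR}E_n(h;X_0).
\]
By the Sobolev embedding, $|h|+|\bdy_Xh|\le C\nrm{h}_2$.

\subsection{Multiplier class}
Let $\mathscr M$ be the class of continuous functions $p:[0,\infty)\to[0,\infty)$ that are smooth and positive on $[1,\infty)$ and satisfy
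\begin{align}\label{def:M}
\lim_{r\to\infty}\frac{r^jp^{(j)}(r)}{p(r)}=0\qquad\text{for every }j\ge1.
\end{align}
The next lemma is proved in Appendix \ref{app:kernel}.

\begin{Lem}\label{lem:kernel}
Let $\be\in[0,1/4]$ and $p\in\mathscr M$. Then $u=K*\tht$, where $K(z)=g(|z|)z^\perp/|z|^2$ and $g\in C^\infty(0,\infty)$. Moreover, there is $c_\be>0$ such that
\[
\frac{\lambda^\be g(\lambda r)}{p(1/\lambda)}\to c_\be r^{-\be}\quad\text{in }C^\infty_{loc}(0,\infty)\quad\text{as }\lambda\to0.
\]
In particular, $|g(r)|\le Cr^{-1/2}$ on bounded intervals.
\end{Lem}

If $\Gamma'(r)=g(r)/r$ and $\Om$ is a bounded Lipschitz domain with positively oriented boundary, then Green's formula gives
\begin{align}\label{eq:contour}
(K*\one_\Om)(z)=-\oint_{\bdy\Om}\Gamma(|z-z'|)\,dz'.
\end{align}

\subsection{Patch solutions}
A \textit{regular patch solution} on $[0,T]$ is a pair of families of bounded domains $\Om_\pm(t)$, with disjoint closures, whose boundaries are parametrized by embeddings $Z_\pm(t,\cdot)$ of the circle $\mathbb T$ such that
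\[
Z_\pm\in C([0,T];C^2(\mathbb T))\cap C^1([0,T];C(\mathbb T)),\qquad
\big(\bdy_tZ_\pm-u(t,Z_\pm)\big)\cdot(\bdy_\xi Z_\pm)^\perp=0.
\]
Here $u=K*\tht$ and $\tht=\one_{\Om_+}-\one_{\Om_-}$. Writing $D_t=\bdy_t+u\cdot\nabla$, we have for every Lipschitz function $\Phi(t,z)$ and almost every $t$
\begin{align}\label{eq:transport}
\frac{d}{dt}\int_{\Om_\pm(t)}\Phi\,dz=\int_{\Om_\pm(t)}D_t\Phi\,dz.
\end{align}
We need one qualitative property of these solutions. It is proved in Appendix \ref{app:stab}.

\begin{Lem}\label{lem:stab}
Let $\be\in[0,1/4]$ and $p\in\mathscr M$. Let $\Om_\pm$ and $\Om_\pm'$ be regular patch solutions on $[0,T]$ contained in a ball $\cB$. Then
\[
\sup_{0\le t\le T}\sum_\pm|\Om_\pm(t)\triangle\Om'_\pm(t)|^2\le C\sum_\pm|\Om_\pm(0)\triangle\Om'_\pm(0)|,
\]
where $C$ depends on $K$, $\cB$ and $\Om_\pm$, but not on $\Om'_\pm$.
\end{Lem}

Regular patch solutions are therefore unique. In particular, if $\Om_+(0)\subset\HH$ and $\Om_-(0)=\widetilde\Om_+(0)$, then $\tht$ stays odd, and the distance from $\Om_+(t)$ to $\{x=0\}$ is bounded below on $[0,T]$.

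\section{Statements of Main Results}

We state two theorems, one for the Euler endpoint and one for $\be>0$.

\begin{Thm}\label{thm:euler}
Let $\be=0$. Suppose that $p\in\mathscr M$ is nondecreasing and
\begin{align}\label{cond:nonosgood}
\int_2^\infty\frac{dr}{r\,p(r)\ln r}<\infty.
\end{align}
Then for every $T>0$ there is a bounded, simply connected domain $\Om_0$, with $C^\infty$ boundary and $\overline{\Om_0}\subset\HH$, such that \eqref{eq:main} has no regular patch solution on $[0,T]$ with initial datum $\one_{\Om_0}-\one_{\widetilde\Om_0}$.
\end{Thm}

\begin{Thm}\label{thm:gsqg}
For every integer $k\ge3$ there is $\be_k>0$ with the following property. If $0<\be\le\be_k$ and $p\in\mathscr M$, then the conclusion of Theorem \ref{thm:euler} holds with a domain $\Om_0$ of class $C^k$. This applies in particular to the gSQG equations, $p\equiv1$.
\end{Thm}

\begin{Rmk}
These data lie in the classes where the patch problem is locally well-posed; see \cite{Gancedo,KYZ} for $p\equiv1$ and \cite{MTXX} for general multipliers. The theorems say that the local solution breaks down by time $T$. The local theory is not used in the proofs. In terms of the half-plane problem, they give blow-up for a single patch that starts at a positive distance from the wall.
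\end{Rmk}

\begin{Rmk}
The results have the following limits. The proof is by contradiction: it shows that the two patches collide by time $T$ unless regularity is lost earlier, and it does not decide between these alternatives. For $\be>0$ we obtain neither $C^\infty$ data nor an explicit $\be_k$, and the SQG case $\be=1$ is not reached. Finally, the theorems concern patches without dissipation. They do not settle whether \eqref{cond:osgood} is sharp for solutions with $\tht_0\in C_c^\infty$.
\end{Rmk}

Both theorems are proved in Section \ref{sect:proof}. We first record what they say about the model multipliers.

\section{Application to the Loglog-Euler Equation: The Sharp Threshold}

\begin{Cor}\label{cor:loglog}
Let $\be=0$. Suppose that $p(D)$ is given by \eqref{def:loglog} with $\gamma>1$, or that $p(D)=(\ln(e-\Delta))^{\gamma}$ with $\gamma>0$. Then there are two $C^\infty$ patches in $\RR^2$, with disjoint closures, that develop a singularity in finite time.
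\end{Cor}

\begin{proof}
In both cases $p$ is nondecreasing and $(r\bdy_r)^jp=O(p/\ln r)$ as $r\to\infty$ for each $j\geq1$, so $p\in\mathscr M$. In the variable $s=\ln\ln r$, the tail of the integral in \eqref{cond:nonosgood} is comparable to $\int^\infty s^{-\gamma}ds$ in the first case and to $\int^\infty e^{-\gamma s}ds$ in the second. Theorem \ref{thm:euler} applies.
\end{proof}

For \eqref{def:loglog} with $0\le\gamma\le1$, condition \eqref{cond:osgood} holds, and this is the regime of global regularity for patches treated in \cite{Elgindi,TXX}. So the exponent $\gamma=1$, which appears in \cite{CCW} and in \cite[Theorem 4.1]{KM}, is the threshold for the inviscid patch problem.

\section{Velocity Estimates}

The two theorems are proved together. Fix $k\ge3$, with $k=3$ in the case of Theorem \ref{thm:euler}. Let $\cN=\{2,\dots,k\}$ if $\be>0$, and $\cN=\{2,3,\dots\}$ if $\be=0$.

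\subsection{Parameters}
Four parameters will be chosen, in this order: an absolute constant $A\ge10$ (in Lemma \ref{lem:strain}), an absolute constant $\cE_0$ (in Proposition \ref{prop:defect}), a small $\eta>0$ depending only on $k$, and a small $T>0$. It suffices to prove the theorems for small $T$. Put
\[
\be_k=\eta/2,\qquad L=4\cdot2^{1/\eta},\qquad \cB=B(0,10AL).
\]
The change of variables $\tht(t,z)\mapsto\tht(t/g(\lambda),\lambda z)$ replaces $g$ by $g(\lambda\,\cdot)/g(\lambda)$. Taking $\lambda$ small and using Lemma \ref{lem:kernel}, we may assume that
\begin{align}\label{est:g}
g>0,\qquad|rg'|\le\eta g,\qquad|r^jg^{(j)}|\le G_jg\qquad\text{on }(0,20AL],
\end{align}
where all $G_j$ are finite and $G_j=j!$ for $j\le k+5$.

Constants denoted by $C$ depend at most on $A$. Constants $C_n$ depend also on $n$ and $\cE_0$, and, only when $n>k$, on $g$ and $\eta$. Constants $C_*$ may depend on $g$ and $\eta$. None of them depends on $T$, or on the time $T'$ introduced below.

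For $0<r\le4$ define
\[
S(r)=\int_r^L\frac{g(s)}s\,ds,\qquad \Theta(r)=\int_0^r\frac{ds}{sS(s)}.
\]
By \eqref{est:g}, $(r/s)^\eta\le g(s)/g(r)\le(s/r)^\eta$ for $s\ge r$. The choice of $L$ then gives
\begin{align}\label{est:gS}
-rS'(r)=g(r)\le2\eta S(r),\qquad g(s)\le C\eta S(r)\quad\text{for }r\le s\le20AL.
\end{align}
If $\be=0$, then $g(rs)/g(r)\to1$ as $r\to0$, locally uniformly in $s$. Hence
\begin{align}\label{est:gS:zero}
g(r)/S(r)\to0\quad\text{as }r\to0\qquad(\be=0).
\end{align}

\textit{The function $\Theta$ is finite.} If $\be>0$, then $S\ge g\ge r^{-\be/2}$ near $0$. If $\be=0$, integrating over $[r,\sqrt r]$ gives $S(r)\ge C_*^{-1}p(r^{-1/2})\ln(1/r)$ near $0$, and we apply \eqref{cond:nonosgood}. This is the only use of that hypothesis.

Let $U=\int_{|z|\le20AL}|K|\,dz$. It bounds, on $\cB$, the velocity of any function bounded by $1$ and supported in $\cB$. We require $T\le\Theta(1/8)$ and $UT\le1/8$.

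\subsection{The weight}
Fix $T'<T$. For $0\le t\le T'$, define the \textit{core radius} $\de(t)\le1/8$ by
\[
\Theta(\de(t))=(T-t)/4,\qquad\text{so that}\qquad\dot\de=-\tfrac14\de S(\de).
\]
Put $\hat x=\max(x,\de)$. Define $\rho(t,x)\in[0,\de]$ by $\Theta(\rho)=(2\Theta(\de)-\Theta(\hat x))_+$ for $x\le4$. This function vanishes for $x\ge1/8$, and we extend it by zero. Let $R=R_1+R_2+R_3$, where
\[
R_1=\de^3\Big(\frac\rho\de\Big)^{20},\qquad R_2=x^3\exp\Big(-\frac1{(x-1+Ut)_+}\Big),\qquad R_3=\de(T')^3e^{-10S(\de(T'))(T-t)}.
\]
Then $R$ is positive and locally Lipschitz, and $R\le3\hat x^3$. The quantity
\[
\tau=\big(R/3\hat x^3\big)^{1/2}\in(0,1]
\]
is the relative thickness that the defect will be allowed to have. The term $R_1$ allows a defect near the core, $R_2$ allows one far from the core, and $R_3$ keeps $1/R$ finite. Set
\[
\Xi(\tau)=\Big(4+\ln\frac1\tau\Big)^2\sup_{0<r\le4}\frac{S(\tau r)}{S(r)},\qquad\ell=c_0\,\hat x\,\Xi(\tau)^{-2},
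\]
where $c_0\le10^{-3}$ is a small absolute constant. We regard $\Xi$ and $\ell$ as functions of $(t,x)$.

\begin{Lem}\label{lem:weight}
For $n\in\cN$ we have $\tau\Xi^{2n+6}\le C_n$. Moreover, if $|x-x'|\le2\ell(x')$ and $q$ is any of the functions $\hat x,R,\Xi,\ell$, then
\begin{align}\label{est:slow}
\Big|\ln\frac{q(x)}{q(x')}\Big|\le C\,\Xi(x')\frac{|x-x'|}{\hat x'}\le\ln2.
\end{align}
\end{Lem}

\begin{proof}
By \eqref{est:gS}, the supremum in the definition of $\Xi$ is at most $\tau^{-2\eta}$. This proves the first claim for $n\le k$. If $\be=0$, then by \eqref{est:gS:zero} the supremum is $O(\tau^{-\epsilon})$ for every $\epsilon>0$, which proves it for all $n$.

We also have $0\le-\tau\Xi'(\tau)/\Xi(\tau)\le\frac12+2\eta\le1$, so $\tau^2\Xi(\tau)$ is increasing. Let $x>\de$ and $\tau_i=(R_i/3x^3)^{1/2}\le\tau$. Since $R_1\le\rho^3$, we have $\tau_1\le\rho/x$. Where $R_1>0$, this gives
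\[
x|\bdy_xR_1|=20\,\frac{S(\rho)}{S(x)}R_1\le20\,\Xi(\tau_1)R_1.
\]
Where $s=x-1+Ut>0$, we have $1/s\le2\ln(1/\tau_2)$, so $x|\bdy_xR_2|\le(3+x/s^2)R_2\le C\,\Xi(\tau_2)R_2$. The monotonicity of $\tau^2\Xi(\tau)$ now gives $\hat x|\bdy_xR|\le C\,\Xi R$, which is trivial for $x<\de$. Hence $|\bdy_x\ln q|\le C\,\Xi/\hat x$ for each of the four functions. For small $c_0$, \eqref{est:slow} follows by a continuity argument.
\end{proof}

\subsection{Admissible pairs}
In this subsection the time is fixed. Given a Lipschitz function $f$ on $[0,\infty)$, write
\[
h=\bdy_xf,\qquad P(x)=(x,f(x)),\qquad N(x)=(-h(x),1),\qquad o=P(0),\qquad d=y-f(x).
\]
Let $\tht$ be odd and supported in $\cB$, with $0\le\tht\le1$ on $\HH$, and let $u=K*\tht$. On $\HH$ define
\[
\vt=\tht-\one_{\{d<0\}},\qquad\zeta=\min(|d|,2Ax-|d|)_+,\qquad w=\frac{\chi(x/L)\,\zeta}{R},\qquad\cE=\int_\HH w|\vt|\,dz.
\]
Note that $\vt d\ge0$, and that $w$ vanishes outside the cone $\cC=\{0<x<2L,\ |d|<2Ax\}$. We call the pair $(f,\tht)$ \textit{admissible} if
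\[
|f(1)|\le1/2,\qquad\nrm h_2\le\eta^{1/4},\qquad\cE\le\cE_0.
\]
By \eqref{est:bathtub}, the thickness $\mu(x)=\int_{|d|\le Ax}|\vt|\,dy$ of the defect satisfies
\begin{align}\label{est:mu}
\int_0^L\frac{\mu^2}R\,dx\le4\cE.
\end{align}
With $\cC_0=\{0<x<L,\ |d|<x\}$, the short-range field and the speed of the auxiliary front are
\[
e(z)=\int_{\cC_0}\chi\Big(\frac{|z-z'|}{\ell(x')}\Big)K(z-z')\vt(z')\,dz',\qquad\cV(x)=(u-e)(P(x))\cdot N(x).
\]
By \eqref{est:slow}, $|e(z)|\le C\hat xg(\hat x)$ on $\cC$. Finally, let $\sJ=\operatorname{diag}(-1,1)$ and define the strain at scale $r$ by
\[
\Sigma(r)=-\int_{\RR^2}(\bdy_xK_1)(z-o)\Big(1-\chi\Big(\frac{|z-o|}r\Big)\Big)\tht(z)\,dz.
\]
For the rest of this section, $(f,\tht)$ is admissible.

\begin{Lem}\label{lem:BS}
Let $0<r\le32$. Then $|r^j\Sigma^{(j)}(r)|\le C_ng(r)$ for $1\le j\le n$. Also $u_1(o)=0$, and
\[
|u(z)-u(o)-\Sigma(r)\sJ(z-o)|\le Crg(r)\qquad\text{for }|z-o|\le10Ar.
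\]
\end{Lem}

\begin{proof}
Derivatives in $r$ fall on the cutoff, which gives the first claim. Split $\tht$ with the cutoff $\chi(|\cdot-o|/20Ar)$. On $B(o,10Ar)$ the inner part induces a velocity bounded by $Crg(r)$, and the outer part induces a velocity $u'$ with $|\nabla^2u'|\le Cg(r)/r$. Since $\tht$ is odd, $u_1$ and $u_1'$ are odd and $u_2'$ is even. Thus $u_1(o)=0$ and $\nabla u'(o)=\Sigma(20Ar)\sJ$. It remains to note that $|\Sigma(20Ar)-\Sigma(r)|\le Cg(r)$.
\end{proof}

\begin{Lem}\label{lem:strain}
If $A$ is large and $\eta$ is small, then $|\Sigma(r)-2S(r)|\le S(r)/4$ for $\de\le r\le4$.
\end{Lem}

\begin{proof}
We have $\bdy_xK_1(z)=xy|z|^{-4}(2g-|z|g')$. By \eqref{est:gS}, the region outside the annulus $3Ar\le|z-o|\le L$ contributes at most $C\eta S(r)$ to $\Sigma(r)$. If $\tht$ were equal to $\one_{\{y<f(0)\}}$ on $\HH$, the annulus would contribute
\[
\int_{3Ar}^L\big(2g(s)-sg'(s)\big)\frac{ds}s=(2+O(\eta))S(r).
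\]
There are three errors. The region between the line $y=f(0)$ and the graph lies in a sector of opening $C\eta^{1/4}$, and contributes at most $C\eta^{1/4}S(r)$. The region $|d|>Ax$ contributes at most a numerical multiple of $S(r)/A$. We fix $A$ so that this is at most $S(r)/8$. In the part of the annulus where $|d|\le Ax$, we have $r\le x\le L$ and $R\le3x^3$. There, by \eqref{est:mu} and \eqref{est:gS}, the defect contributes at most
\[
C\int_r^L\frac{g(x)\mu}{x^2}\,dx\le C\Big(\int_r^L\frac{\mu^2}{x^3}\,dx\Big)^{1/2}\Big(\int_r^L\frac{g^2}{x}\,dx\Big)^{1/2}\le C(\cE_0\eta)^{1/2}S(r).\qedhere
\]
\end{proof}

The next lemma shows that, near the graph, the only nonsmooth part of $u-e$ is induced by the graph itself.

\begin{Lem}\label{lem:local}
Let $\de/4\le x_0\le16$, $g_0=g(x_0)$ and $\Gamma(r)=\int_{x_0}^rg(s)\,ds/s$. On $Q=\{x_0/2\le x\le2x_0,\ |d|\le x_0/8\}$ we have
\[
u-e=u(o)+\Sigma(x_0)\sJ(z-o)+u^f+v,
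\]
where
\[
u^f(z)=\int_0^\infty\chi\Big(4\ln\frac{x'}x\Big)\Gamma(|z-P(x')|)\,(1,h(x'))\,dx',
\]
and $|\nabla^jv|\le C_ng_0x_0^{1-j}$ for $0\le j\le n+1$ and $n\in\cN$.
\end{Lem}

\begin{proof}
Both $e$ and $u^f$ are bounded by $Cx_0g_0$ on $Q$, so the case $j=0$ follows from Lemma \ref{lem:BS}. By interpolation it remains to treat $j\ge2$.

Let $Q'=\{x_0/4<x<4x_0,\ |d|<x_0/4\}\subset\cC_0$. Since $c_0\le10^{-3}$, only sources in $Q'$ contribute to $e$ on $Q$. So on $Q$
\[
u-e=K*(\tht\one_{\RR^2\setminus Q'})+K*\one_{Q'\cap\{d<0\}}+\int_{Q'}\Big(1-\chi\Big(\frac{|z-z'|}{\ell(x')}\Big)\Big)K(z-z')\vt(z')\,dz'.
\]
The sources in the first term are at a distance at least $x_0/C$ from $z$, so this term obeys the stated bound. By \eqref{eq:contour}, the second term is $u^f$ plus a contour integral over points at a distance at least $x_0/C$ from $z$, and that integral obeys the bound as well.

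The $j$-th derivatives of the kernel in the third term are at most $C_ng(\ell)\ell^{-1-j}\le C_ng_0x_0^{-1-j}\Xi^{2n+6}$, with $\ell$ and $\Xi$ evaluated at $x'$. By \eqref{est:mu} and Lemma \ref{lem:weight},
\[
\int_{x_0/4}^{4x_0}\Xi^{2n+6}\mu\,dx'\le(4\cE_0)^{1/2}\Big(\int_{x_0/4}^{4x_0}3\hat x^3\tau^2\,\Xi^{4n+12}\,dx\Big)^{1/2}\le C_nx_0^2.
\]
This bounds the third term.
\end{proof}

\begin{Cor}\label{cor:normal}
Let $\de\le x\le4$ and $|d|\le2Ax$. Then
\begin{align}\label{est:cone}
|u_1(z)+\Sigma(x)x|+|u(z)\cdot N(x)-\cV(x)-\Sigma(x)d|\le Cxg(x).
\end{align}
If moreover $|d|\le x/8$, then
\begin{align}\label{est:near}
|u(z)\cdot N(x)-\cV(x)-\Sigma(x)d-e(z)\cdot N(x)|\le C_2\,g(x)|d|.
\end{align}
\end{Cor}

\begin{proof}
For \eqref{est:cone}, apply Lemma \ref{lem:BS} with $r=x$ at the points $z$ and $P(x)$, and use $|e|\le Cxg(x)$. For \eqref{est:near}, apply Lemma \ref{lem:local} with $x_0=x$. Only $u^f$ needs attention. Since $(1,h(x'))\cdot N(x)=h(x')-h(x)$ and $g(r)/r$ is decreasing,
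\[
|(u^f(z)-u^f(P(x)))\cdot N(x)|\le C|d|\int_{|x'-x|\le x}\frac{g(|x-x'|)}{|x-x'|}\,\frac{|x-x'|}x\,dx'\le Cg(x)|d|.\qedhere
\]
\end{proof}

\section{Analysis of the Auxiliary Front}

The auxiliary front should satisfy $\bdy_tf=\cV$, that is, $\bdy_th=\bdy_x\cV$. We first put this equation in quasilinear form. We then prove the backward estimate for $h$ and the forward estimate for $\vt$.

\subsection{The equation for the slope}
Let $(f,\tht)$ be admissible. Write $x'=xe^s$, $h_s(X)=h(X+s)$ and $x_\de=\de+x/(1+x)\in[\de,2]$. Define
\[
\sigma=\Sigma(x_\de),\qquad b=-\frac{(u-e)_1(P(x))}x-\sigma,\qquad\kappa(X,s)=\chi(4s)\int_{\sqrt{xx'}}^{|P(x)-P(x')|}\frac{g(r)}r\,dr.
\]
Observe that $\kappa$ is symmetric in $x$ and $x'$. Define $F$ by the identity
\begin{align}\label{eq:slope}
\bdy_x\cV=(\sigma+b)\bdy_Xh+2\sigma h+\int_\RR e^s\kappa(X,s)\,\bdy_Xh_s\,ds+F.
\end{align}

\begin{Lem}\label{lem:coeff}
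Let $n\in\cN$, $\de/4\le x_0\le16$ and $I=\{X:x_0/2\le x\le2x_0\}$. Then
\[
\nrm b_{H^n(I)}+\nrm F_{H^n(I)}+\sup_{s\ne0}|s|^{1/2}\nrm{\kappa(\cdot,s)}_{H^n(I)}\le C_ng(x_0)(1+\nrm h_n),
\]
and $|\bdy_s\kappa|\le Cg(x_0)|s|^{-3/2}$ on $I$.
\end{Lem}

\begin{proof}
We use the notation of Lemma \ref{lem:local} and take $|s|\le1/2$. We have $|P(x)-P(x')|=x|e^s-1|(1+q^2)^{1/2}$, where
\[
q=\frac1{e^s-1}\int_0^se^{s'}h_{s'}\,ds',\qquad\bdy_Xq=\frac{h_s-h}{e^s-1}+h_s-q,\qquad\bdy_sq=\frac{e^s(h_s-q)}{e^s-1}.
\]
Since $q$ is an average of translates of $h$, we have $\nrm q_{H^n(I)}\le C\nrm h_n$.

Put $\Gamma_s=\Gamma(|P(x)-P(x')|)$ and $g_s=g(|P(x)-P(x')|)$. By \eqref{est:g}, these are smooth functions of $(X,q)$ whose derivatives of order at most $n$ are bounded by $C_ng_0|s|^{-1/2}$. Moser's composition estimate bounds their $H^n(I)$ norms by $C_ng_0|s|^{-1/2}(1+\nrm h_n)$. Also $|\bdy_s\Gamma_s|\le Cg_s/|s|$. Since $\kappa=\chi(4s)(\Gamma_s-\Gamma(\sqrt{xx'}))$, both claims about $\kappa$ follow.

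Next, $\bdy_x\cV=(\sigma+b)\bdy_Xh+N\cdot\bdy_x[(u-e)(P)]$ and $u^f(P)=x\int\chi(4s)e^s\Gamma_s\,(1,h_s)\,ds$. Lemma \ref{lem:local} therefore gives
\begin{align*}
b={}&\Sigma(x_0)-\sigma-\frac{v_1(P)}x-\int\chi(4s)e^s\Gamma_s\,ds,\\
F={}&2(\Sigma(x_0)-\sigma)h+N\cdot\bdy_x[v(P)]+\int\chi(4s)e^s\Gamma(\sqrt{xx'})\,\bdy_Xh_s\,ds\\
&+\int\chi(4s)e^s(\Gamma_s+\bdy_X\Gamma_s)(h_s-h)\,ds.
\end{align*}
On $I$, $x_\de$ is comparable to $x_0$, so $\nrm{\Sigma(x_0)-\sigma}_{C^n(I)}\le C_ng_0$ by Lemma \ref{lem:BS}. The terms containing $v$ are controlled by Lemma \ref{lem:local} and Moser's estimates. In the first integral in $F$ we write $\bdy_Xh_s=\bdy_sh_s$ and integrate by parts. In the last integral,
\[
\bdy_X\Gamma_s=g_s\Big(1+\frac{q\,\bdy_Xq}{1+q^2}\Big).
\]
The only factor that could lose a derivative is thus $(h_s-h)^2/(e^s-1)$. By the product estimate,
\[
\Big\lVert\frac{(h_s-h)^2}{e^s-1}\Big\rVert_{H^n(I)}\le C_n\frac{\nrm{h_s-h}_{L^\infty}}{|s|}\nrm{h_s-h}_{H^n(I)}\le C_n\nrm h_2\nrm h_n.
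\]
All factors are bounded in $L^\infty$ in terms of $\nrm h_2$. The product estimate and the integrability of $|s|^{-1/2}$ complete the proof.
\end{proof}

\subsection{A priori estimates backward in time}
Let $\varphi(t,X)=(1-\chi(4x/\de))\chi(x/8)$. It equals $1$ for $\de/2\le x\le8$ and is supported in $\de/4\le x\le16$. Suppose that $(\bar f(t),\bar\tht(t))$ is a measurable family of admissible pairs on $[0,T']$, with slope $\bar h$ and coefficients $\sigma,b,\kappa,F$. Consider the linear problem
\begin{align}\label{eq:linear}
\bdy_th=(\sigma+\varphi b)\bdy_Xh+2\sigma h+\int_\RR\varphi\varphi_se^s\kappa\,\bdy_Xh_s\,ds+\varphi F,\qquad h(T')=0.
\end{align}

\begin{Prop}\label{prop:linear}
There are constants $B_n\ge0$, $n\in\cN$, independent of $T$ and $T'$, with the following property. Suppose that $\nrm{\bar h(t)}_n^2\le e^{B_n(T-t)}$ for all $n\in\cN$. Then \eqref{eq:linear} has a unique solution in $C([0,T'];H^2(\RR))$, and
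\begin{align}\label{est:class}
\nrm{h(t)}_2\le\eta^{1/4},\qquad\nrm{h(t)}_n^2\le e^{B_n(T-t)}\quad(n\in\cN),\qquad|\bdy_th|\le S(x_\de).
\end{align}
\end{Prop}

\begin{proof}
Fix $X_0$. Let $\sigma_0$, $S_0$ and $g_0$ be the values of $\sigma$, $S(x_\de)$ and $g(x_\de)$ at $X_0$. By Lemma \ref{lem:strain} and \eqref{est:gS}, $\sigma_0\ge S_0\ge g_0/2\eta$. We claim that
\begin{align}\label{est:energy}
-\frac d{dt}E_n(h;X_0)\le\sigma_0\big(\nrm h_n^2-4E_n(h;X_0)\big)+C_ng_0\Big(\nrm h_n^2+(1+\nrm{\bar h}_n^2)(1+\nrm h_2^2)\Big).
\end{align}
To see this, differentiate \eqref{eq:linear} $j\le n$ times and test against $\varpi(X-X_0)a$, where $a=\bdy_X^jh$. The terms $\sigma_0\bdy_Xh+2\sigma_0h$ produce the first term on the right, because
\[
|\varpi'|\le\tfrac13\big(\varpi(\cdot+3)+\varpi+\varpi(\cdot-3)\big).
\]
On $|X-X_0|\le4$, the functions $\sigma-\sigma_0$, $\varphi b$, $\varphi F$ and $|s|^{1/2}\varphi\varphi_s\kappa$ have $H^n$ norms at most $C_ng_0(1+\nrm{\bar h}_n)$ and $H^2$ norms at most $C_2g_0$, by Lemmas \ref{lem:BS} and \ref{lem:coeff}. The commutators are handled by the estimate
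\[
\nrm{[\bdy_X^j,m]\bdy_Xh}_{L^2}\le C_n(\nrm m_{H^2}\nrm h_{H^n}+\nrm m_{H^n}\nrm h_{H^2})
\]
on that interval, applied also with $h_s$ in place of $h$. The remaining local terms are handled by integration by parts and the product estimate.

This leaves the top-order nonlocal term $\iint M(X,Y)a(X)a'(Y)\,dX\,dY$, where
\[
M(X,Y)=\varpi(X-X_0)e^{Y-X}\cdot\varphi(X)\varphi(Y)\kappa(X,Y-X).
\]
Let $M^+$ and $M^-$ be the symmetric and antisymmetric parts of $M$. Integration by parts shows that the term equals
\[
-\iint\Big(\tfrac12(\bdy_X+\bdy_Y)M^++\bdy_YM^-\Big)a(X)a(Y)\,dX\,dY.
\]
The second factor of $M$ is symmetric. Hence $M^-$ is that factor times a Lipschitz function vanishing on the diagonal, and no boundary term appears. By Lemma \ref{lem:coeff}, the new kernel is bounded by $C_2g_0|X-Y|^{-1/2}$. This proves \eqref{est:energy}.

Since $\de\ge\de(T')>0$, the same computation without the weight $\varpi$ gives energy estimates in $L^2(\RR)$ and $H^n(\RR)$, with constants depending on $T'$. As for any linear symmetric hyperbolic equation, Friedrichs mollification then gives a unique solution, shows that it belongs to $C([0,T'];H^n(\RR))$ for $n\in\cN$, and justifies the computation.

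Take $n=2$ and let $m=\sup_t\nrm h_2^2$. Integrating \eqref{est:energy} backward from $T'$ gives $4m\le m+C_2\eta(m+1)$. Hence $m\le C_2\eta\le\eta^{1/2}$.

For general $n$, choose $B_n$ so that $5C_ng(r)\le S(r)+B_n/2$ for $0<r\le2$, with $C_n$ as in \eqref{est:energy}. By \eqref{est:gS} we may take $B_n=0$ for $n\le k$. For $n>k$ we use \eqref{est:gS:zero}. Let $Y_n=e^{B_n(T-t)}$ and $m=\max(1,\sup_t\nrm h_n^2/Y_n)$. Then \eqref{est:energy} gives
\[
-\frac d{dt}\frac{E_n}{Y_n}\le(\sigma_0+5C_ng_0)m-(4\sigma_0+B_n)\frac{E_n}{Y_n}\le(4\sigma_0+B_n)\Big(\frac m2-\frac{E_n}{Y_n}\Big).
\]
So $E_n/Y_n\le m/2$ for all $t$ and $X_0$, which forces $m=1$. Finally, \eqref{eq:linear} itself gives $|\bdy_th|\le C\eta^{1/4}S(x_\de)+C_2g(x_\de)\le S(x_\de)$.
\end{proof}

\subsection{Stability of the auxiliary front}
We now show that the true patch follows the auxiliary front. The constants do not depend on the regularity of the patch.

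\begin{Prop}\label{prop:defect}
Let $h=\bdy_xf$ satisfy \eqref{est:class} on $[0,T']$, with $f(0,1)=0$ and $|\bdy_tf(t,1)|\le4U$. Let $\tht$ be an odd regular patch solution supported in $\cB$, with $\Om_+\subset\HH$, such that $\vt(0)=0$ on $\cC\cap\{x\ge\de(0)\}$. Suppose that
\[
\bdy_tf=\cV\quad\text{for }\de\le x\le4
\]
at almost every time at which $\cE\le\cE_0$. If $\cE_0$ is a sufficiently large absolute constant and $T$ is small, then $\cE<\cE_0$ on $[0,T']$.
\end{Prop}

\begin{proof}
On $\{x\le\de\}$ we have $R=\de^3+R_3$. Hence $\int_{\{x\le\de\}}w\,dz\le C$, and in particular $\cE(0)\le C$. We work on the largest initial interval on which $\cE\le\cE_0$. There the pair $(f,\tht)$ is admissible.

Let $\phi(x)$ be either $1$ or $\phi_{out}=1-\chi(4x)$, and put $\cE_\phi=\int_\HH\phi w|\vt|$. The function $\Phi=\operatorname{sgn}(d)\phi w$ is Lipschitz and vanishes on the boundary of $\HH\cap\{d<0\}$. So $u\cdot\nabla\Phi$ integrates to zero over that set. Since $\cE_\phi=\int_\HH\Phi\vt$, \eqref{eq:transport} gives
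\begin{align}\label{eq:dE}
\frac d{dt}\cE_\phi=\int_\HH D_t\Phi\;\vt\,dz=\int_\HH D_t(\phi w)|\vt|\,dz.
\end{align}
Note also that $D_td=u\cdot N-\bdy_tf$.

\subsubsection*{Step 1: the core and the far region}
Let $z\in\cC$ with $x\le\de$. By \eqref{est:class}, $|\bdy_tf(x)-\cV(\de)|\le\de S(\de)$. Lemmas \ref{lem:BS} and \ref{lem:strain} with $r=\de$ then give $|u_1|+|D_td|\le C\de S(\de)$. Also $D_tR\ge-S(\de)R$. Thus $D_tw\le CS(\de)\de^{-2}$, and this region contributes at most $CS(\de)$ to \eqref{eq:dE}. It contributes nothing if $\phi=\phi_{out}$.

Since $D_t(x-1+Ut)\ge0$, we have $D_tR_2\ge-C_*R_2$ on $\cC$. For $x\ge4$ it follows that $D_tR\ge-C_*R$. In that region we also have $R\ge1$ and $|D_td|\le C_*$, so it contributes at most $C_*$.

\subsubsection*{Step 2: transport in the region $\de\le x\le4$}
By \eqref{est:cone}, \eqref{est:gS} and Lemma \ref{lem:strain}, $u_1\le-xS(x)$ on this part of $\cC$. Where $\rho>0$, it follows that $D_t\Theta(\rho)\ge-\frac12+1$. Hence $D_t\ln\rho\ge S(\rho)/2\ge S(\de)/2$. As $\de$ is decreasing,
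\begin{align}\label{est:DR}
D_tR\ge10S(\de)(R_1+R_3)-C_*R_2.
\end{align}
Recall that $R_2=0$ for $x\le1/2$.

Let $\cA=\{\de\le x\le4,\ |d|\le x/8\}$. We claim that
\begin{align}\label{est:Dzeta}
D_t\zeta\le3S(x)\zeta+\one_\cA\operatorname{sgn}(d)\,e\cdot N.
\end{align}
On $\cA$ this follows from \eqref{est:near}. For $x/8\le|d|\le Ax$ it follows from \eqref{est:cone}. For $Ax\le|d|\le2Ax$, \eqref{est:cone} gives $D_t\zeta\le-\Sigma(x)(2Ax+|d|)+Cxg(x)\le0$.

\subsubsection*{Step 3: the short-range field}
The last term in \eqref{est:Dzeta} contributes to \eqref{eq:dE} the quantity
\[
\mathcal I=\int_\cA\int_{\cC_0}\chi\Big(\frac{|z-z'|}{\ell(x')}\Big)V(x)\cdot K(z-z')\,\vt(z)\vt(z')\,dz'\,dz,\qquad V=\frac{\phi N}R.
\]
By \eqref{est:slow}, each of $\hat x,R,\Xi,\ell$ takes comparable values at $x$ and $x'$ on the support of the integrand.

For $z'\notin\cA$ we integrate in $z$ first. This leaves the density $C\hat x'g(\hat x')|\vt(z')|/R(x')$, supported in $x'\le8$. Its integral over $\cC_0\cap\{x'\le\de\}$ is at most $Cg(\de)$, and its integral over $\cC_0\cap\{x'\ge4\}$ is at most $C_*$. In between we have $|d(z')|>x'/8$, so the density is at most $Cg(x')w|\vt|$.

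For $z'\in\cA$ we symmetrize, using that $K(-z)=-K(z)$. By \eqref{est:slow} and the bound $|\bdy_xh|\le C/x$,
\[
\Big|\chi\Big(\frac{|z-z'|}{\ell(x')}\Big)V(x)-\chi\Big(\frac{|z-z'|}{\ell(x)}\Big)V(x')\Big|\le C\,\frac{\Xi(x)}{R(x)}\,\frac{|x-x'|}x.
\]
Moreover $|x-x'||K(z-z')|\le g(|x-x'|)$. We integrate in $y$ and $y'$ and use $2\mu(x)\mu(x')\le\mu(x)^2+\mu(x')^2$. This part of $\mathcal I$ is then at most
\[
C\int_\de^4\frac{\Xi\,\ell g(\ell)}x\,\frac{\mu^2}R\,dx\le C\int_\de^4g(x)\frac{\mu^2}R\,dx\le C\int_{\{\de\le x\le4\}}g(x)\,w|\vt|\,dz.
\]
Here we used $\ell g(\ell)\le xg(x)\Xi^{-2(1-\eta)}$ and \eqref{est:bathtub}.

When $\phi=\phi_{out}$, only points with $x,x'\ge1/5$ are involved in either part, and so $|\mathcal I|\le C_*$.

\subsubsection*{Step 4: conclusion}
For $\phi=\phi_{out}$ we have $|D_t\phi|\le C_*$, and Steps 1--3 give $\frac d{dt}\cE_{\phi_{out}}\le C_*$. Since $\cE_{\phi_{out}}(0)=0$, we obtain $\cE_{\phi_{out}}\le1$ if $C_*T\le1$.

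For $\phi=1$, consider the region $\de\le x\le1/2$. There \eqref{est:DR} gives damping at the rate $10S(\de)$. The growth rates are at most $3S(\de)$ in \eqref{est:Dzeta}, and at most $C\eta S(\de)\le S(\de)$ in Step 3. Therefore
\[
\frac{d\cE}{dt}\le-6S(\de)\int_{\{\de\le x\le1/2\}}w|\vt|\,dz+CS(\de)+C_*.
\]
The integral is at least $\cE-\cE_{\phi_{out}}-C$. So $\cE'\le6S(\de)(C-\cE)+C_*$ and $\cE(0)\le C$, with a constant $C$ that depends only on $A$. If $C_*T\le1$, it follows that $\cE\le C+1$. We choose $\cE_0=C+2$, and the proposition follows by continuity.
\end{proof}

\section{Blow-up: Proof of Theorems \ref{thm:euler} and \ref{thm:gsqg}}\label{sect:proof}

\subsection{The initial data}
Fix a convex $C^\infty$ domain $\Om^\flat$ such that
\[
[\de(0),2L]\times[-4AL,0)\subset\Om^\flat\subset(\de(0)/2,3L)\times(-5AL,0).
\]
Let $\cX_0$ be the set of functions $h_0$ with $\nrm{h_0}_2\le\eta^{1/4}$ and $\nrm{h_0}_n^2\le e^{B_nT}$ for all $n\in\cN$. It is compact for locally uniform convergence in $X$, and it does not depend on $T'$. For $h_0\in\cX_0$, put
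\[
\Om[h_0]=\Big\{\Big(x,\ y+\int_1^xh_0(x')\,dx'\Big):(x,y)\in\Om^\flat\Big\}.
\]
This domain is simply connected and its closure lies in $\HH$. It is of class $C^k$ if $\be>0$, and of class $C^\infty$ if $\be=0$.

Suppose, for contradiction, that for every $h_0\in\cX_0$ the domain $\Om[h_0]$ and its reflection generate a regular patch solution on $[0,T]$. These solutions are odd, and they stay in $\cB$ because $UT\le1/8$. By Lemma \ref{lem:stab}, the map $h_0\mapsto\tht$ is continuous from $\cX_0$ to $C([0,T];L^1)$.

\subsection{Alignment}
Fix $T'<T$. Let $\cX$ be the set of pairs $(h,c)\in C([0,T']\times\RR)\times C([0,T'])$ such that $h$ satisfies \eqref{est:class}, $c(0)=0$ and $|\dot c|\le4U$. This set is nonempty and convex. By the Arzel\`a--Ascoli theorem it is compact for locally uniform convergence. Each element determines a graph $f(t,x)=c(t)+\int_1^xh(t,x')\,dx'$.

We define a map on $\cX$. Given $(\bar h,\bar c)\in\cX$, let $\bar f$ be its graph and let $\tht$ be the solution generated by $\Om[\bar h(0)]$. Let $\vt$ and $\cE$ be the quantities associated with $(\bar f,\tht)$. Let $\bar\tht$ be the odd function given on $\HH$ by
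\[
\bar\tht=\tht-\Big(1-\frac{\cE_0}{\max(\cE_0,\cE)}\Big)\vt\,\one_\cC.
\]
On $\cC$, $\bar\tht$ is a convex combination of $\tht$ and $\one_{\{d<0\}}$. The pair $(\bar f,\bar\tht)$ is admissible at every time, and $\bar\tht=\tht$ whenever $\cE\le\cE_0$. Using the coefficients and the speed $\cV$ of this pair, let $h$ solve \eqref{eq:linear} and set $c(t)=\int_0^t\cV(t',1)\,dt'$. By Proposition \ref{prop:linear} and the bound $|\cV(t,1)|\le4U$, we have $(h,c)\in\cX$.

The map $(\bar h,\bar c)\mapsto(h,c)$ is continuous. Indeed, along a convergent sequence of inputs and for each $t$, $\bar\tht(t)$ converges in $L^1$ and $\bar h(t)$ converges in $C^1_{loc}$. Hence $\sigma$, $b$, $\kappa$ and $\cV$ converge pointwise. By \eqref{eq:slope}, $\varphi F$ converges in distributions, and so uniformly, because it is bounded in $H^2$ and has fixed compact support. The outputs lie in the compact set $\cX$, and their first components are bounded in $L^\infty(0,T';H^2(\RR))$. Every limit point solves the limiting problem \eqref{eq:linear}, whose solution is unique by the $L^2$ energy estimate.

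By the Schauder--Tychonoff theorem there is a fixed point $(h,c)$. For $\de\le x\le4$ and $|s|\le1/2$ we have $\varphi=\varphi_s=1$. So \eqref{eq:linear} and \eqref{eq:slope} give $\bdy_th=\bdy_x\cV$ on $[\de,4]$. Since also $\bdy_tf(t,1)=\cV(t,1)$, we obtain $\bdy_tf=\cV$ on $[\de,4]$. Whenever $\cE\le\cE_0$, this $\cV$ is the speed of the pair $(f,\tht)$. By the choice of $\Om^\flat$, $\vt(0)$ vanishes on $\cC\cap\{x\ge\de(0)\}$. Proposition \ref{prop:defect} now shows that $\cE<\cE_0$ on $[0,T']$.

\subsection{Collision}
Let $\nu(t,x)$ be the measure of the vertical section $\{y:(x,y)\in\Om_+(t)\}$. Then $\mu\ge(Ax-\nu)_+$. By \eqref{est:mu} and the bound $R\le3\hat x^3$, the solution just constructed satisfies
\begin{align}\label{est:final}
\int_{\de(t)}^1\frac{\big(Ax-\nu(t,x)\big)_+^2}{x^3}\,dx\le12\cE_0\qquad\text{for }0\le t\le T'.
\end{align}

Now let $T'\to T$. Along a subsequence, the initial slopes converge to some $h_0\in\cX_0$, and the solutions converge in $C([0,T];L^1)$. The solution generated by $\Om[h_0]$ therefore satisfies \eqref{est:final} for every $t<T$.

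By assumption this solution is regular on $[0,T]$. So there is $x_*\in(0,1)$ such that $\nu(t,x)=0$ for all $x\le x_*$ and $t\le T$. Then \eqref{est:final} gives $A^2\ln(x_*/\de(t))\le12\cE_0$ for all $t<T$. This is impossible, because $\de(t)\to0$ as $t\to T$.

Hence some $\Om_0=\Om[h_0]$ with $h_0\in\cX_0$ generates no regular patch solution on $[0,T]$. Undoing the rescaling that led to \eqref{est:g} proves both theorems. \qed

\appendix

\section{Proof of Lemma \ref{lem:kernel}}\label{app:kernel}

We have $\hat K(\xi)=-i\xi^\perp|\xi|^{\be-2}p(|\xi|)$. This is locally integrable and is a symbol of negative order at infinity. So $K$ is locally integrable and smooth away from the origin. Being $\nabla^\perp$ of a radial distribution, it has the stated form.

The Fourier transform of $\lambda^{1+\be}K(\lambda z)/p(1/\lambda)$ is $-i\xi^\perp|\xi|^{\be-2}p_\lambda(\xi)$, where $p_\lambda(\xi)=p(|\xi|/\lambda)/p(1/\lambda)$. By \eqref{def:M}, $p_\lambda\to1$ in $C^\infty_{loc}(\RR^2\setminus\{0\})$. Moreover, uniformly in $\lambda\le1$,
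\[
p_\lambda(\xi)\le C|\xi|^{-1/4}\quad(|\xi|\le2),\qquad|\nabla^jp_\lambda(\xi)|\le C_j|\xi|^{1/4-j}\quad(|\xi|\ge1),
\]
with constants depending on $p$. Split the inverse Fourier integral with $\chi(|\xi|)$. The low-frequency part converges with all its derivatives, by dominated convergence. The same holds for the high-frequency part, locally uniformly in $z\ne0$, after sufficiently many integrations by parts in $\xi$. The limit is the gSQG kernel $c_\be z^\perp|z|^{-2-\be}$. \qed

\section{Proof of Lemma \ref{lem:stab}}\label{app:stab}

Here constants may depend on $K$, $\cB$ and $\Om_\pm$. The curves $\bdy\Om_\pm(t)$ have disjoint tubular neighborhoods of some width $2r_0$, uniformly in $t$. Let $d_\pm$ be the signed distance to $\bdy\Om_\pm$, taken positive outside. Let $\Phi_\pm=\omega(d_\pm)$, where $\omega$ is smooth, odd and nondecreasing, equals the identity near $0$, and is constant on $[r_0,\infty)$. The fields $\nabla\Phi_\pm$ are Lipschitz and have disjoint supports.

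If $|d_\pm(z)|\le r_0$, let $z_0$ be the nearest point of $\bdy\Om_\pm$, and let $n$ be the outer normal there. Then $D_td_\pm=(u(z)-u(z_0))\cdot n$. For $z'$ on either boundary curve, the unit tangent at $z'$ has a component along $n$ of size at most $C|z'-z_0|$. Also, the segment $[z_0,z]$ is at a distance at least $|z'-z_0|/2$ from $z'$. So \eqref{eq:contour} gives
\[
|D_td_\pm|\le C|d_\pm|\oint|z'-z_0|^{-1/2}|dz'|\le C|d_\pm|,\qquad\text{and hence}\qquad|D_t\Phi_\pm|\le C|\Phi_\pm|.
\]

Let $\vt_\pm=\one_{\Om'_\pm}-\one_{\Om_\pm}$, $\vt=\vt_+-\vt_-$ and $\mathcal D=\sum_\pm\int\Phi_\pm\vt_\pm=\sum_\pm\int|\Phi_\pm\vt_\pm|$. The part of $\vt_\pm$ in $\{|d_\pm|\ge r_0\}$ has $L^1$ norm at most $C\mathcal D$. For the remaining part we apply \eqref{est:bathtub} along the normals and Young's inequality along the curve. This gives
\begin{align}\label{est:layer}
\sum_\pm\nrm{\vt_\pm}_{L^1}^2+\iint\frac{|\vt(z)||\vt(z')|}{|z-z'|^{1/2}}\,dz\,dz'\le C\mathcal D.
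\end{align}

The two velocities differ by the divergence-free field $K*\vt$, and $\Phi_\pm=0$ on $\bdy\Om_\pm$. By \eqref{eq:transport},
\[
\frac{d\mathcal D}{dt}\le C\mathcal D+\int(\vt_+\nabla\Phi_++\vt_-\nabla\Phi_-)\cdot(K*\vt)\,dz.
\]
With $V=\nabla\Phi_+-\nabla\Phi_-$, the first factor in the integral equals $\vt V+\vt_+\nabla\Phi_-+\vt_-\nabla\Phi_+$. The last two terms have $L^1$ norm at most $C\mathcal D$, and $K*\vt$ is bounded on $\cB$. The first term contributes
\[
\frac12\iint(V(z)-V(z'))\cdot K(z-z')\,\vt(z)\vt(z')\,dz\,dz',
\]
which is at most $C\mathcal D$ by \eqref{est:layer}. Gr\"onwall's inequality, \eqref{est:layer} and the bound $\mathcal D(0)\le C\sum_\pm\nrm{\vt_\pm(0)}_{L^1}$ finish the proof. \qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{BahouriChemin} H. Bahouri and J.-Y. Chemin, \'Equations de transport relatives \`a des champs de vecteurs non-lipschitziens et m\'ecanique des fluides, \textit{Arch. Ration. Mech. Anal.} 127 (1994).

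\bibitem{BertozziConstantin} A. Bertozzi and P. Constantin, Global regularity for vortex patches, \textit{Comm. Math. Phys.} 152 (1993).

\bibitem{CCW} D. Chae, P. Constantin and J. Wu, Inviscid models generalizing the two-dimensional Euler and the surface quasi-geostrophic equations, \textit{Arch. Ration. Mech. Anal.} 202 (2011).

\bibitem{Chemin} J.-Y. Chemin, Persistance de structures g\'eom\'etriques dans les fluides incompressibles bidimensionnels, \textit{Ann. Sci. \'Ec. Norm. Sup\'er.} 26 (1993).

\bibitem{CZ} X. Chen and Z. Zhang, Double exponential growth for the Euler equation on the whole plane, arXiv:2611.11705.

\bibitem{CDLM} D. C\'ordoba, \'O. Dom\'inguez, J. Lucas-Manch\'on and L. Mart\'inez-Zoroa, Blow-up at finite time for the generalized SQG equations in the Sobolev well-posedness regime, arXiv:2608.17192.

\bibitem{CFMR} D. C\'ordoba, M. Fontelos, A. Mancho and J. Rodrigo, Evidence of singularities for a family of contour dynamics equations, \textit{Proc. Natl. Acad. Sci. USA} 102 (2005).

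\bibitem{DKSV} M. Dabkowski, A. Kiselev, L. Silvestre and V. Vicol, Global well-posedness of slightly supercritical active scalar equations, \textit{Anal. PDE} 7 (2014).

\bibitem{Denisov} S. Denisov, The sharp corner formation in 2D Euler dynamics of patches: infinite double exponential rate of merging, \textit{Arch. Ration. Mech. Anal.} 215 (2015).

\bibitem{Elgindi} T. M. Elgindi, Osgood's lemma and some results for the slightly supercritical 2D Euler equations for incompressible flow, \textit{Arch. Ration. Mech. Anal.} 211 (2014).

\bibitem{FH} J. Fischer and S. Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \textit{Arch. Ration. Mech. Anal.} 236 (2020).

\bibitem{Gancedo} F. Gancedo, Existence for the $\alpha$-patch model and the QG sharp front in Sobolev spaces, \textit{Adv. Math.} 217 (2008).

\bibitem{GancedoPatel} F. Gancedo and N. Patel, On the local existence and blow-up for generalized SQG patches, \textit{Ann. PDE} 7 (2021).

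\bibitem{GancedoStrain} F. Gancedo and R. Strain, Absence of splash singularities for surface quasi-geostrophic sharp fronts and the Muskat problem, \textit{Proc. Natl. Acad. Sci. USA} 111 (2014).

\bibitem{GSP} J. G\'omez-Serrano and M. Pasquariello, Self-similar solutions for the gSQG patch equations, arXiv:2610.32857.

\bibitem{ISG} D. Iftimie, T. Sideris and P. Gamblin, On the evolution of compactly supported planar vorticity, \textit{Comm. Partial Differential Equations} 24 (1999).

\bibitem{JZ} J. Jeon and A. Zlato\v s, Well-posedness and finite time singularity for touching g-SQG patches on the plane, arXiv:2509.01687.

\bibitem{KRYZ} A. Kiselev, L. Ryzhik, Y. Yao and A. Zlato\v s, Finite time singularity for the modified SQG patch equation, \textit{Ann. of Math.} 184 (2016).

\bibitem{KS} A. Kiselev and V. \v Sver\'ak, Small scale creation for solutions of the incompressible two-dimensional Euler equation, \textit{Ann. of Math.} 180 (2014).

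\bibitem{KYZ} A. Kiselev, Y. Yao and A. Zlato\v s, Local regularity for the modified SQG patch equation, \textit{Comm. Pure Appl. Math.} 70 (2017).

\bibitem{KM} A. Kumar and V. R. Martinez, On well-posedness of a mildly dissipative family of active scalar equations in borderline Sobolev spaces, arXiv:2309.05844.

\bibitem{MTXX} Q. Miao, C. Tan, L. Xue and Z. Xue, Local regularity and finite-time singularity for a class of generalized SQG patches on the half-plane, arXiv:2410.19273.

\bibitem{SV} T. Sideris and L. Vega, Stability in $L^1$ of circular vortex patches, \textit{Proc. Amer. Math. Soc.} 137 (2009).

\bibitem{TXX} C. Tan, L. Xue and Z. Xue, A revisit of patch solutions for the 2D Loglog-Euler type equation, arXiv:2510.18759.

\bibitem{Zlatos} A. Zlato\v s, Local regularity and finite time singularity for the generalized SQG equation on the half-plane, preprint (2023).

\end{thebibliography}

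\end{document}
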